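# The nonlinear Boltzmann–Nordheim equation from many-body quantum dynamics, for all kinetic times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider fermions on $\mathbb Z^d$, $d\ge3$, with nearest-neighbour hopping and a finite-range two-body interaction of strength $\lambda$. The scattering amplitude is assumed to vanish on finitely many lines of momentum transfer. We start from any homogeneous quasi-free state with a smooth momentum distribution. For every $\tau$, we prove that the state at time $\tau/\lambda^2$ converges, as $\lambda\to0$, to the quasi-free state whose momentum distribution solves the Boltzmann–Nordheim equation.

## 1. Introduction

### 1.1 The problem and earlier work

Start a Fermi gas with coupling $\lambda$ in a homogeneous quasi-free state. The basic conjecture of quantum kinetic theory says that, as $\lambda\to0$, the gas stays quasi-free up to times $\tau/\lambda^2$, and that its momentum distribution follows the equation of Nordheim [No] and Uehling–Uhlenbeck [UU]. The previous results are these.

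- Hugenholtz [Hu], Ho–Landau [HL] and Lukkarinen–Spohn [LS1] studied the perturbation series without controlling its remainder. Benedetto, Castella, Esposito and Pulvirenti [BCEP] proved term-by-term convergence results.
- Erdős–Salmhofer–Yau [ESY], X. Chen–Holmer [CHo] and Lukkarinen–Pirnes [LP] obtained kinetic equations under unproved assumptions on the many-body solution.
- T. Chen–Hott [CHt] and Cárdenas–Chen [CC] obtained collision terms in other scaling regimes.
- Madsen, Nam, Spohn and Tran [MNST] gave the first unconditional result at the kinetic time. They proved damping of the equilibrium two-time correlation for $d\ge4$ and small $\tau$. They name the nonequilibrium problem and long kinetic times as open.

For classical waves the analogous conjecture was proved by Deng and Hani [DH1, DH2]. We prove the quantum conjecture, far from equilibrium and for all $\tau$, for a class of interactions. To our knowledge it was not previously known for any nontrivial interaction and any $\tau>0$.

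### 1.2 The result

Let $d\ge3$, and give $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ its normalized measure. There are finitely many species $b$, with energies $\omega_b(k)=-2t_b\sum_j\cos k_j$, $t_b\ne0$. For $K=(b,\pm,k)$ put
$$\bar K=(b,\mp,-k),\qquad K+p=(b,\pm,k+p),\qquad\omega(K)=\pm\omega_b(k).$$
Let $\psi(b,+,k)=\hat a_b(k)$ and $\psi(\bar K)=\psi(K)^*$. Integrals over $K$ include the discrete labels. The Hamiltonian is
$$H=\sum_b\int\omega_b\,\hat a_b^*\hat a_b+\frac\lambda{4!}\int u(K_1,\dots,K_4)\,\delta\Big(\sum k_i\Big)\psi(K_1)\cdots\psi(K_4).$$
Here $u$ is an antisymmetric trigonometric polynomial with $\overline{u(K_1,\dots,K_4)}=u(\bar K_1,\dots,\bar K_4)$, and $H$ conserves the particle number of each species. Let $\alpha_t$ be its infinite-volume dynamics on the CAR algebra. We assume:

**(N)** $u(K_1,\dots,K_4)=0$ whenever $p\mapsto\omega(K_1+p)+\omega(K_2-p)$ depends on at most one coordinate of $p$.

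Given $W=(W_b)$ with $0\le W_b\le1$, put $n(b,+,k)=1-W_b(k)$ and $n(\bar K)=1-n(K)$. Let $\varphi_W$ be the quasi-free state with $\varphi_W(\psi(K)\psi(\bar K'))=n(K)\delta(K-K')$. With $\Omega=\omega(K)-\sum_{i=1}^3\omega(K_i)$, define
$$J_s(f_1,f_2,f_3)(K)=\frac16\int|u(\bar K,K_1,K_2,K_3)|^2\,\delta\Big(k-\sum k_i\Big)e^{is\Omega}\prod_i f_i(K_i)\,dK_i .$$
Put $J_s(f)=J_s(f,f,f)$, $Q=\int_{\mathbb R}J_s\,ds$ and $Q^+=\int_0^\infty J_s\,ds$. The Boltzmann–Nordheim equation is
$$\partial_\tau n=(1-n)\,Q(n)-n\,Q(1-n).\tag{BN}$$
Let $\nu=Q^+(n)+Q^+(1-n)$, and let $\psi_t(f)=\int f(K)e^{it\omega(K)}\alpha_t(\psi(K))\,dK$.

**Theorem.** *Assume (N), and let $W(0)$ be smooth with $0\le W(0)\le1$. Then (BN) has a unique global continuous solution. For every $T<\infty$ the following hold as $\lambda\to0$.*

*(a) For every $B$ in the CAR algebra,*
$$\sup_{0\le\tau\le T}\big|\varphi_{W(0)}(\alpha_{\tau/\lambda^2}B)-\varphi_{W(\tau)}(B)\big|\to0 .$$

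*(b) For trigonometric polynomials $f_i$, the correlation $\varphi_{W(0)}\big(\prod_i\psi_{\tau_i/\lambda^2}(f_i)\big)$ converges uniformly in $\tau_i\in[0,T]$. The limit obeys Wick's rule. The covariance of $\psi(K)$ at time $\tau$ with $\psi(\bar K)$ at time $\tau'\le\tau$ is*
$$\exp\Big(-\int_{\tau'}^\tau\nu(K,\sigma)\,d\sigma\Big)\,n(K,\tau').$$

**Example.** Take two species with $|t_\uparrow|\ne|t_\downarrow|$, coupled by $\sum v(x-y)\,a_\uparrow^*a_\uparrow(x)\,a_\downarrow^*a_\downarrow(y)$ with $v$ even and of finite range. Then (N) says that $\hat v$ vanishes on the coordinate axes, as $\sum_{i<j}(1-\cos q_i)(1-\cos q_j)$ does. With $k'=k+q$, $p'=p-q$ and $\widetilde W=1-W$, (BN) reads
$$\begin{aligned}\partial_\tau W_\uparrow(k)=2\pi\int&|\hat v(q)|^2\,\delta\big(\omega_\uparrow(k)+\omega_\downarrow(p)-\omega_\uparrow(k')-\omega_\downarrow(p')\big)\\&\times\big[\widetilde W_\uparrow(k)\widetilde W_\downarrow(p)W_\uparrow(k')W_\downarrow(p')-W_\uparrow(k)W_\downarrow(p)\widetilde W_\uparrow(k')\widetilde W_\downarrow(p')\big]\,dp\,dq .\end{aligned}$$

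**Scope.** Condition (N) removes forward scattering, as does the hypothesis $\int v=0$ in [CHo]. It is a real restriction. The on-site Hubbard interaction and spinless pair potentials violate it. The conjecture for those fixed interactions remains open, and our theorem does not contain that of [MNST]. Their kinetic equations do arise if a cutoff is removed slowly.

**Corollary.** *Let $u$ be as above, without (N), and fix $W(0)$. There are finite-range amplitudes $u_\lambda\to u$ almost everywhere for which (a) holds, with $W(\tau)$ solving (BN) for $u$.*

### 1.3 Method

Sections 2–7 construct approximate Heisenberg fields with error $\exp(-c\lambda^{-2\epsilon})$. We resum the second-order self-energy as in [KB], and reach long times by a conformal change of the coupling constant, as in [Ba]. The isolation of ladders and the counting of diagrams by their gain are inspired by [DH1]. The loop integrations and the use of $\ell^3$ dispersion follow [LS2].

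Section 8 compares the approximate fields with the true ones. Classically one stops each trajectory when it becomes atypical, and this argument has no direct operator analogue. We replace it by a commutator estimate in the spirit of Nelson [Ne]. It shows that errors grow by at most a factor $\lambda^{-C}$ during a time $\lambda^{-2+\epsilon}$.

Throughout, $T$ is fixed, $\lambda$ is small, and $\mathcal L=\log(1/\lambda)$.

## 2. The kinetic equation

Let $Ef(s)$ be the inverse Fourier transform of $e^{-is\omega}f$. The function $E1$ is a product of Bessel functions. It satisfies the standard bounds
$$\|E1(s)\|_\infty\le C\langle s\rangle^{-d/3},\qquad\|E1(s)\|_4^4\le C\big(\log(2+|s|)/\langle s\rangle\big)^d .$$
The first gives, by $TT^*$ and Hardy–Littlewood–Sobolev,
$$\|Ef\|_{L^4(\mathbb R\times\mathbb Z^d)}\le C\|f\|_2.\tag{1}$$

Let $\mathcal A$ consist of the functions whose components have the form $\int e^{ir\omega(K)+ik\cdot x}\,d\mu(r,x)$, with $\mu$ a finite complex measure on $\mathbb R\times\mathbb Z^d$. With the norm $\inf\|\mu\|$, it is a Banach algebra containing the Wiener algebra. The second Bessel bound and the inequality $\|\cdot\|_3^3\le\|\cdot\|_2\|\cdot\|_4^2$ give
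$$\|Ef\|_{L^2_s\ell^4}+\|Ef\|_{L^3}\le C\|f\|_{\mathcal A}.\tag{2}$$
Now $e^{-is\omega}J_s(f_1,f_2,f_3)$ is the Fourier transform of a finite sum of products of translates of the $Ef_i(s)$. Hence
$$\int\|J_s(f_1,f_2,f_3)\|_{\mathcal A}\,ds\le C\prod_i\|Ef_i\|_{L^3}.\tag{3}$$

For $z,z'\in[0,1]$ put $n^z(\tau)=n(z^2\tau)$ and $\nu^z(\tau)=z^2\nu(z^2\tau)$. We also need the equation
$$\partial_\tau c=-(\nu^z+\overline{\nu^{z'}})\,c+zz'Q(c),\qquad c(0)=n(0).\tag{4}$$
Since $\nu(\bar K)=\overline{\nu(K)}$ and $2\operatorname{Re}\nu=Q(n)+Q(1-n)$, it is solved by $n^z$ when $z=z'$.

**Lemma 1.** *Equations (BN) and (4) have global solutions that are smooth functions of $\tau$ with values in $\mathcal A$.*

*Proof.* We treat $f=n$ first and then $f=c$.

*Boundedness.* Inserting $e^{-\rho|s|}$ and letting $\rho\downarrow0$ shows that $Q$ is given by positive measures of mass $Q(1)\le C$. So $Q$ extends to a bounded trilinear map on continuous functions. The form of (BN) then preserves $0\le n\le1$, which gives a unique global continuous solution. By Cauchy–Schwarz, the Duhamel map of (4) preserves the set $|c|\le\sqrt{n^zn^{z'}}$. Thus in both cases $f$ is continuous and $|f|\le1$.

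*Two estimates.* With suprema taken also over $\tau\le T$, put
$$\varepsilon(N)=N^{-3/4}+\sup_{|h|\le1/N}\|\Delta_hf\|_2,\qquad\eta(S)=\sup\|Ef\|_{L^4(|s|\ge S)},$$
where $\Delta_hf=f(\cdot+h)-f$. For $|h|\le1/N$ we claim that
$$\|\Delta_hQ(f)\|_2+\|\Delta_hQ^+(f)\|_2\le C\Big(\|\Delta_hf\|_2+N^{-1}+\big\|\min(1,|s|/N)^{1/3}Ef\big\|_{L^4}^3\Big).\tag{5}$$
To see this, test against an $L^2$ function and use Hölder and (1). The range $|s|>N$ is bounded by the last term. For $|s|\le N$, shift both $k$ and $k_1$ by $h$. This changes $f(K_1)$, changes the coefficients of $|u|^2$ by $O(1/N)$, and multiplies two phases by factors equal to $1+O(|s|/N)$ in the Wiener norm. These changes give the three terms of (5). Gronwall's inequality now yields
$$\varepsilon(N)\le CN^{-3/4}+C\sup\big\|\min(1,|s|/N)^{1/3}Ef\big\|_{L^4}^3.\tag{6}$$
For $f=c$ this uses $\nu\in\mathcal A$ and $\|\Delta_h\nu\|_2\le C|h|^{3/4}$. Both follow from the case $f=n$ and (5).

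Next let $M=S^{3/8}$ and $\delta=S^{-1/5}$. Let $f_M$ be the de la Vallée Poussin mean of order $M$. Then
$$\|f-f_M\|_2\le C\varepsilon(M),\qquad\|f_M\|_\infty\le C,\qquad\|\check f_M\|_{4/3}\le C\sum_{2^j\le M}2^{jd/4}\varepsilon(2^j).$$
The part of $f_M$ where $|\cos k_j|\le\delta$ for $j=1,2,3$ has $L^2$ norm $O(\delta^{3/2})$. On the complement, van der Corput's lemma bounds the propagator by $C(\delta|s|)^{-1/2}|s|^{-(d-1)/3}$. Its $\ell^{4/3}\to\ell^4$ norm is at most the square root of this. Using (1) for the other two pieces of $f$, we get
$$\eta(S)\le C\varepsilon(M)+CS^{-3/10}+CS^{-1/480}\sum_{2^j\le M}(2^j/M)^{d/4}\varepsilon(2^j),\tag{7}$$
because $\frac1{20}-\frac{d-1}6+\frac{3d}{32}\le-\frac1{480}$.

*Bootstrap.* Split (6) at $|s|=N^{8/9}$ and use (7). For small $c_0>0$, the function $a(N)=\varepsilon(N)+N^{-c_0}$ then satisfies $a(N^3)\le Ca(N)^3$. By continuity of $f$ it tends to zero. Hence $\varepsilon(N)\le CN^{-\alpha}$ for some $\alpha>0$.

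If this holds with $\alpha\le3/4$, then (7) gives $\eta(S)\le CS^{-3\alpha/8}$, and (6) improves $\alpha$ to $\min(3/4,9\alpha/8)$. After finitely many steps, $\eta(S)\le CS^{-9/32}$. Therefore
$$\|Ef\|_{L^3}^3\le C+C\sum_{S=2^j}S^{1/2}\eta(S)^2\le C .$$
By (3), $Q(f)$ is bounded in $\mathcal A$ on $[0,T]$. So is $Q(1-n)(K)=Q(n)(\bar K)$. Thus the local $\mathcal A$-valued solution cannot blow up. ∎

## 3. Dressed lines

Let $\psi_t^z$ be the field with coupling $z\lambda$. It satisfies
$$\partial_t\psi^z_t(K)=-\frac{iz\lambda}6\int u(\bar K,K_1,K_2,K_3)\,\delta\Big(k-\sum k_i\Big)e^{it\Omega}\,\psi^z_t(K_1)\psi^z_t(K_2)\psi^z_t(K_3).\tag{8}$$
Its Taylor series in $z$ is a sum over planar ternary trees. The root is the field at time $t$, and each vertex has an earlier time than its parent.

Take a quasi-free state with covariance $n_0$, and a product of fields with possibly different couplings. By Wick's rule its expectation is a sum over *diagrams*, that is, lists of trees with a pairing of their leaves. A *retarded line* joins a vertex to its parent. Two paired leaves form a *pairing line*.

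A *melon* is a pair of vertices joined by three lines. There are two kinds.

- If all three are pairing lines, remove the two vertices and pair the two resulting leaves.
- If one is retarded, remove the two vertices and attach the remaining child of the lower one to the parent of the upper one.

Distinct melons are disjoint, so removals commute. Every diagram therefore has a unique melon-free *reduced* form. Every subtree has an odd number of leaves, so inserting a melon changes the Wick sign by a factor depending only on that melon.

Consequently the formal series equals the sum over reduced diagrams with *dressed* lines. A dressed retarded line $R^z(K;t,s)$, or pairing line $G^{zz'}(K;t,s)$, is the sum of everything that reduces to a single such line. With $\tilde R(K)=R(\bar K)$, decomposition along the line gives
$$\begin{aligned}R^z(t,s)&=1-z^2\lambda^2\iint_{s<r'<r<t}\Sigma^z(r,r')\,R^z(r',s),\\G^{zz'}(t,s)&=R^z(t,0)\,n_0\,\tilde R^{z'}(s,0)+zz'\lambda^2\int_0^t\!\!\int_0^sR^z(t,r)\,J_{r-r'}\big(G^{zz'}(r,r')\big)\,\tilde R^{z'}(s,r'),\\\Sigma^z(r,r')&=J_{r-r'}(G,G,R)-J_{r-r'}(G,\tilde G,R)+J_{r-r'}(\tilde G,\tilde G,R).\end{aligned}\tag{9}$$
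In the last line $R=R^z(r,r')$, $G=G^{zz}(r,r')$ and $\tilde G(K)=G^{zz}(\bar K;r',r)$. Its three terms arise when the lower vertex is the third, second or first child. In each case the six pairings are equal by antisymmetry. Lines are diagonal in $K$ by conservation of momentum and species.

**Lemma 2.** *There is a complex neighbourhood $\mathcal U$ of $[0,1]$ with the following property. For small $\lambda$ and $n_0$ near $n(0)$ in $\mathcal A$, the system (9) has a solution on $[0,T\lambda^{-2}]^2$ that is analytic in $z,z'\in\mathcal U$. Each of $R^z$ and $G^{zz'}$ has the form*
$$\int a_\xi(K)\,1_{I_\xi}(t)\,1_{I'_\xi}(s)\,d\mu(\xi),\qquad\|a_\xi\|_{\mathcal A}\le1,\quad\|\mu\|\le C,\tag{10}$$
*where $I_\xi,I'_\xi$ are intervals. As $\lambda\to0$ and $n_0\to n(0)$, $G^{11}$ converges uniformly to the covariance in Theorem (b).*

*Proof.* Use kinetic times and work in the projective tensor product $\mathcal A\hat\otimes C([0,T]^2)$. Substitute $r'=r-y$ in (9). By (2) and (3), the right sides are bounded multilinear maps, uniformly in $\lambda$. On elementary tensors, dominated convergence in $y$ shows that they converge strongly as $\lambda\to0$. In the limit, the two kinetic times inside $J$ coincide.

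For $z,z'\in[0,1]$ the limiting system is solved by
$$R^z(\tau,\tau')=\exp\Big(-\int_{\tau'}^{\tau\vee\tau'}\nu^z\Big),\qquad G^{zz'}(\tau,\tau')=R^z(\tau,\sigma)\,c(\sigma)\,\overline{R^{z'}(\tau',\sigma)},\quad\sigma=\tau\wedge\tau'.$$
Indeed, inserting $1=n+(1-n)$ for $R$ turns $\Sigma$ into $J(n)+J(1-n)$. These functions lie in our space by Lemma 1.

Weight the supremum norm by $e^{-\beta\max(\tau,\tau')}$. On sets bounded in the unweighted norm, the $R$ equations then have Lipschitz constant $O(1/\beta)$. The $G$ equations have constant $O(1/\beta)$ in $G$ and $O(1)$ in $R$. Give the $R$ components the extra weight $\sqrt\beta$. For large $\beta$ the system is then a contraction, uniformly in $\lambda$.

A small ball around the limiting solution is invariant for nearby $(\lambda,z,z',n_0)$. This gives existence, analyticity and convergence. The local solutions agree by uniqueness, and compactness of $[0,1]^2$ gives $\mathcal U$.

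Finally, $\sup_r\int\|\Sigma(r,r')\|_{\mathcal A}\,dr'\le C$, and likewise for $J(G)$. The Neumann series for $R$ has the form (10), with $j$-th term of mass at most $(CT)^j/j!$. The second equation then gives (10) for $G$. ∎

## 4. A lemma on graphs

In this section constants are absolute. A multigraph is *admissible* if it is connected and 4-regular, with no loop and no cut vertex.

Given an ordering of the vertices, call $v$ *closing* if it lies on a cycle whose other vertices precede it. A double edge counts as a cycle. The *score* of the ordering is the number of closing vertices minus the number of other vertices. Let $g(\Gamma)$ be the largest score.

A *rung* is a pair of vertices joined by exactly two edges, neither vertex lying on another multiple edge. A *ladder* is a sequence of rungs $\{x_i,y_i\}$ together with edges $x_ix_{i+1}$ and $y_iy_{i+1}$.

A *bead* is a vertex set with two outgoing edges that induces one of three graphs: a triple edge (a melon), a triangle with two doubled sides, or $K_5$ minus an edge. Removing a bead and joining its outgoing edges preserves admissibility.

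**Lemma 3.** *Let $\Gamma$ be admissible and $g=g(\Gamma)$. Then $g\ge0$. Remove beads until none remains, obtaining $\Gamma_0$. At most $g$ of the removed beads are not melons. All but $C(g+1)$ vertices of $\Gamma_0$ lie in at most $C(g+1)$ disjoint ladders.*

*Proof.* List the beads first, in order of removal. A melon can be ordered with score $0$, and the other beads with score $1$. Cycles lift through beads listed earlier. So it suffices to treat $\Gamma_0$. If $\Gamma_0$ has a triple edge, it has only two vertices. Assume it has none.

*A potential.* We grow a connected ordered set $U$. For $v\notin U$ let $c(v)$ be the number of edges from $v$ to $U$, and put
$$\Phi=\text{score}(U)+\tfrac12\sum_{v\notin U}\min(c(v),2).$$
When $v$ is appended, its remaining edges raise counts one at a time. Call such an edge *low* if the new count is at most $2$. Suppose $v$ has $l$ low edges. Then $\Phi$ changes by $l/2$ if $c(v)\ge2$, since $v$ is then closing. It changes by $(l-3)/2$ if $c(v)=1$.

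To *saturate* is to append vertices with $c\ge2$ for as long as possible. After saturation, call $v$ *touched* if $c(v)=1$. A *move* appends at most three vertices, giving a connected set, and then saturates. It is *good* if $\Delta\Phi>0$ and *neutral* if $\Delta\Phi=0$. The first move, from $U=\emptyset$ and one vertex, is good. Every vertex appended during saturation received a low edge during that move. Hence a good move appends at most $C\Delta\Phi$ vertices.

*Simple moves.* A *simple* move appends one touched vertex $s$ and saturates. We claim that it has $\Delta\Phi\ge0$, and that a neutral one has one of the following types.

- Type 0: it appends only $s$.
- Type 1: it appends a fully touched rung, each end of which touches a new vertex.
- Type 2: it appends at most four vertices, including a fully touched double edge or $K_4$, and touches at most one new vertex.

Suppose first that all three edges of $s$ are low. Then $\Delta\Phi\ge0$. Let $P$ be the set of vertices that $s$ brings to count $2$. Neutrality forces all their remaining edges to stay inside $P$. So $P$ is empty, a double edge or a triangle. If $P$ contained a previously untouched vertex, $P\cup\{s\}$ would be a bead. This gives types 0 and 2.

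Otherwise $s$ has a double edge to a touched vertex $a$, and $\Phi$ first drops by $1/2$. Let $b$ and $b'$ be the remaining neighbours of $s$ and $a$. Appending $a$ recovers $1/2$, unless $b=b'$ was touched. In that case appending $b$ recovers it. For a neutral move, either no vertex of count $2$ now remains, or $b,b'$ remain and form a double edge. This gives types 1 and 2. Note that the inequality $\Delta\Phi\ge0$ used only the absence of loops and triple edges outside $U$.

*The algorithm.* Make a good move whenever possible, and a simple move otherwise. When no good move exists, the following hold outside $U$.

1. No double edge is partly touched. Otherwise the simple move at its touched end is good, by the first case above.
2. No $K_4$ without multiple edges is partly touched. With two or three touched vertices, a simple move is good. With one, append it and a second vertex of the $K_4$. This move is good unless the outer edges of the three untouched vertices end at a single touched vertex, which would give a bead.
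3. No touched $s$ is adjacent to both ends $a,b$ of an untouched double edge. Otherwise appending $a,b,s$, in this order, is good.

Consider the fully touched double edge or $K_4$ of a move of type 1 or 2, and the earlier move that made it fully touched. Suppose the earlier move was neutral. By 1 and 2 it touched all of these vertices. It touches at most three vertices, so the set is a double edge, and by 3 the earlier move had type 1.

Thus the moves of types 1 and 2 form chains, each beginning at a vertex touched by a good move. All moves of a chain except possibly the last have type 1, and their rungs form a ladder. Good moves append at most $Cg$ vertices in total, so there are at most $Cg$ chains.

Finally, type 0 increases the edge boundary of $U$ by $2$, type 1 preserves it, and the boundary ends at zero. So there are at most $Cg$ moves of type 0. ∎

**Lemma 4.** *(a) At most $C^mm^{C(g+1)}$ admissible graphs have $m$ vertices and $g(\Gamma)=g$.*

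*(b) Suppose that $\mu$ vertices or edges of such a graph are marked, and that every triple edge and every ladder of three rungs contains a mark. Then $m\le C(\mu+g+1)$.*

*Proof.* (a) The graph $\Gamma_0$ is specified by $O(g+1)$ ladder lengths and a matching of $O(g+1)$ half-edges. The bead insertions are encoded by a planar forest with boundedly many labels, which gives $C^m$ choices.

(b) Call a bead a child of the bead on whose internal edge it lies. Each leaf of this forest contains a mark or is not a melon. Three successive melons, each with exactly one child, form a ladder of $\Gamma$ and so contain a mark. Hence there are $O(\mu+g+1)$ beads. In a ladder of $\Gamma_0$, any three successive rungs contain a mark or an edge carrying a bead. Now apply Lemma 3. ∎

## 5. Finite volume and letters

**Finite volume.** We pass to the torus of side $L=\lceil\lambda^{-14d}\rceil$, and replace $W(0)$ by its Fejér mean $W^\lambda$ of degree $\lfloor\sqrt L\rfloor$. This changes the correlations in the Theorem by $o(1)$.

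Indeed, by the Lieb–Robinson bound [NSY], the evolved observables are within $o(1)$ in norm of observables in a box of side $\lambda^{-3}$, the same for both systems. On that box the two covariances differ entrywise by $O(L^{-1/2})$. The derivative of a quasi-free expectation with respect to a covariance entry is the expectation of a double graded commutator with fields. So the two states on the box differ by $O(\lambda^{-6d}L^{-1/2})$.

Let $\gamma_1,\dots,\gamma_M$, with $M=O(L^d)$, be the Majorana fields, normalized by $\{\gamma_i,\gamma_j\}=\delta_{ij}$. Equation (8) becomes
$$\dot\gamma=z\lambda\,v_t(\gamma,\gamma,\gamma),$$
where $iv_t$ is a real antisymmetric 4-tensor with bounded entries.

**Parameters.** A small $\epsilon>0$ is fixed in Section 6, and a large integer $N$ in Section 8. Put $\ell=\lceil\lambda^{-2\epsilon}\rceil$ and $\theta=\lambda^{\epsilon/5}$. Divide $[0,T\lambda^{-2}]$ into $O(\lambda^{-\epsilon})$ equal *windows* of length at most $\lambda^{-2+\epsilon}$. Fix a window $I=[t_0,t_1]$.

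**Time ordering.** Let $\Theta$ be the trapezoid function that vanishes outside $[0,3|I|]$ and equals $1$ on $[e^{-\mathcal L^2},2|I|]$. Then $\|\hat\Theta\|_1\le C\mathcal L^2$. Let $\pi$ be the probability measure proportional to $|\hat\Theta|$. Let $\mathfrak e$ be the real Hilbert space of those $f\in L^2(\pi)$ with $f(-\eta)=\overline{f(\eta)}$, and let $h(s)=e^{i\eta s}\in\mathfrak e$.

There is a multiplication operator $\mathsf M$ of norm $O(\mathcal L^2)$ with
$$\langle h(s'),\mathsf Mh(s)\rangle=\Theta(s-s').$$
In particular, on $I$ the functions $1$ and $\Theta(\cdot-t)$ are pairings of $h$ with vectors of norm $O(\mathcal L^2)$.

**Tensors.** Our tensors have operator entries and finitely many legs, each a copy of $\mathbb R^M$ or $\mathfrak e$. Splitting the legs into inputs and outputs turns a tensor $Z$ into an operator. Let $\|Z\|$ be the largest operator norm over all splittings. Then $\|Z^*\|=\|Z\|$. Also $\|Z_1Z_2\|\le\|Z_1\|\|Z_2\|$ when any legs of $Z_1$ are contracted with legs of $Z_2$.

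**Letters.** A *letter* $X^0$ of size $\kappa\le N$ is specified by a planar ternary tree with $\kappa$ vertices, a set $S$ of *open* leaves, and a set of *ordered* internal edges. It is built as follows.

- Put $\lambda\int_Iv_s\otimes h(s)^{\otimes4}\,ds$ at each vertex.
- Contract the $\mathbb R^M$ legs along internal edges.
- Contract the two $\mathfrak e$ legs of each ordered edge through $\mathsf M$.
- Insert $\gamma$ at the leaves that are not open, in planar order.

All other legs, including the root leg, stay free. The letters of size $0$ are $\gamma$ and the identity matrix. There are at most $C_N$ letters. Up to sign, the adjoint of a letter is its mirror image.

## 6. Bounds on the perturbation series

In this section the state has covariance $n_0$, a trigonometric polynomial of degree at most $\sqrt L$ that is close to $n(0)$ in $\mathcal A$. Consider an expectation depending on couplings $z_1,\dots,z_p$. We say that a function $F$, analytic on $\mathcal U^p$, *represents* it if their Taylor coefficients of total degree at most $p\ell$ agree up to $e^{-\lambda^{-2}}$.

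**Proposition 5.** *For $\epsilon$ small enough, the following hold.*

*(a) Take $p\le2\ell^3$ letters of total size $\kappa$, the $i$-th evaluated at $\gamma^{z_i}(t)$. Multiply them and contract all free legs in pairs, between different letters. The expectation is represented by a function with $|F|\le\lambda^{-C_1p}\theta^\kappa$, where $C_1$ does not depend on $N$.*

*(b) Fix $p$. Let each $f_i$ be a fixed trigonometric polynomial, possibly multiplied by $e^{-it_i\omega}$. The expectation of $\prod_{i\le p}\psi_{t_i}^{z_i}(f_i)$ is represented by a function that differs by $O(\lambda^{1/2})$ from the Wick sum with covariances $G^{z_iz_j}$.*

*Proof.* **Step 1: reduction to graphs.** The relevant diagrams have at most $\ell^5\le\lambda^{-1}$ vertices. Replace each $e^{is\omega}$ by its Taylor polynomial of degree $\lceil\lambda^{-3}\rceil$. The integrands then have degree less than $L$, so momentum sums equal integrals. Undo the replacement. There are at most $e^{C\mathcal L/\lambda}$ diagrams, so the total error is below $e^{-\lambda^{-2}}$. In (a), each connected component also carries a factor $L^d$. Every component contains a letter, so there are at most $p$ components.

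Call the vertices coming from (8) *ordinary*, and resum their melons as in Section 3. Let $F$ be the sum of the reduced diagrams with at most $p\ell$ ordinary vertices. It represents the expectation. We now treat (a).

The vertices of a diagram form a 4-regular graph. Mark the letter vertices and the edges passing through letters of size $0$. Every triple edge then contains a mark. Components with no vertices contribute only their volume factors and $C^p$.

If a vertex carries a loop or is a cut vertex, conservation of momentum and species forces two of its legs to be $K$ and $\bar K$. The diagram then vanishes by (N). So we may assume that all components are admissible.

**Step 2: ladders.** Expand each line by (10). Take a maximal unmarked ladder with $j+2\ge3$ rungs. Such ladders are disjoint.

In each of the $j$ inner rungs, expand the two factors $u$ into exponentials and integrate over the momentum circulating in the double edge. Let $s,s'$ be the times of the rung and $q$ the total momentum through it. The result $\rho(q)$ is the Fourier transform of a product of two propagators, so
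$$\|\rho\|_{L^1}\le\|\rho\|_{L^2}\le\|Ea(s-s')\|_4\,\|Ea'(s-s')\|_4 .$$
By (2), the integral of this over $s-s'$ is bounded.

Freeze the inner times and the momenta $q$. The two sides of the ladder become two edges joining its first rung to its last. On each of these edges the momentum jumps by a prescribed amount. Each carries a function of momentum bounded by $1$, and interval constraints on the times of its ends. Step 3 is uniform in these data.

Now follow parents from a middle vertex of the ladder. This path must leave the ladder, so it meets at least $\lfloor j/2\rfloor$ inner rungs at increasing times. Integrating over the frozen data and summing over all possible inner parts therefore costs at most
$$\sum_j(CT)^j/\lfloor j/2\rfloor!\le C$$
per ladder.

Let $\Gamma$ be the shortened graph, $m$ its number of vertices, and $g$ the sum of the values $g(\cdot)$ of its components. The components are still admissible, and Lemma 4(b) gives
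$$m\le C(\kappa+p+g).\tag{11}$$

**Step 3: the remaining vertices.** Let $\Omega_v$ be the energy mismatch at $v$. Shift two of the momenta at $v$ by $\pm k$. We claim that, for real $\alpha$,
$$\int\frac{|u|\,dk}{|\Omega_v-\alpha|+\lambda^2}\le C\mathcal L^2\langle\alpha\rangle^{-1}.\tag{12}$$
We have $\Omega_v=\text{const}+\sum_jr_j\cos(k_j-\vartheta_j)$, with $r_j=2|t_b\pm t_{b'}e^{iq_j}|$ and $q$ the sum of the two momenta. Let $r$ be the second largest $r_j$. By (N) and Lipschitz continuity, $|u|\le Cr$. Also $|\int e^{is\Omega_v}dk|\le C\langle rs\rangle^{-1}$. Hence
$$r\,\big|\{k:|\Omega_v-\alpha|\le\rho\}\big|\le Cr\rho\int_0^{1/\rho}\langle rs\rangle^{-1}ds\le C\rho\log(2+1/\rho).$$
Summing dyadically and using $|\Omega_v|\le C$ proves (12).

Write each $\mathfrak e$ contraction as a Fourier integral, at a cost $O(\mathcal L^2)$. Do the same with each remaining constraint that an ordinary vertex $v$ precede its parent vertex. This introduces a variable $\eta_v$ with density $O((|\eta_v|+\lambda^2)^{-1})$. The time integrals now factorize. The one at $v$ is at most
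$$C\min\big(T_v,\,(|\Omega_v-\alpha_v|+\lambda^2)^{-1}\big).$$
Here $T_v=\lambda^{-2}$ for ordinary vertices and $T_v=\lambda^{-2+\epsilon}$ for letter vertices. The number $\alpha_v$ is a signed sum of the Fourier variables at $v$.

Fix an ordering, and eliminate these factors in that order. If $v$ is closing, average over the momentum circulating in its cycle. This does not affect later vertices, and (12) applies. Otherwise take the supremum, which is at most $CT_v\langle\alpha_v\rangle^{-1}$. Finally integrate over the $\eta_v$, parents before children, using
$$\sup_a\int\frac{d\eta}{(|\eta|+\lambda^2)\langle\eta-a\rangle}\le C\mathcal L .$$
Apart from $(CL^d)^p$, the amplitude is thus at most
$$(C\mathcal L)^{Cm}\,\lambda^m\prod_{v\text{ not closing}}T_v.\tag{13}$$

An ordering of maximal score bounds (13) by $(C\mathcal L)^{Cm}\lambda^g$.

For a second bound we use the theorem of Lempel, Even and Cederbaum [LEC]: a connected graph without cut vertices has an ordering whose initial and final segments are all connected. Every vertex has two earlier edges or two later edges. So it is closing in this ordering or in the reverse one. The geometric mean of the two resulting bounds is at most $(C\mathcal L)^{Cm}\lambda^{\epsilon\kappa/2}$.

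**Step 4: summation.** Apart from the inner rungs, a diagram is determined by $\Gamma$, an order on the half-edges at each vertex, and the positions of the letters. By Lemma 4(a) there are at most $C^m\ell^{C(g+p)}$ choices, with $C$ absolute. Fix $\epsilon$ so small that $\ell^C\le\lambda^{-1/4}$. The geometric mean of the two bounds in Step 3, together with (11), gives
$$|F|\le(CL^d)^p\sum_{g\ge0}(C\mathcal L)^{C(\kappa+p+g)}\,\lambda^{-(g+p)/4}\,\lambda^{g/2+\epsilon\kappa/4}\le\lambda^{-C_1p}\theta^\kappa .$$

**Step 5: part (b).** Diagrams without vertices give the Wick sum. By factorization, it suffices to bound connected diagrams with at least one vertex. Such a diagram has an even number of roots. If there are two, join them into a marked edge. Otherwise attach them to a fixed 4-valent tree of marked dummy vertices, each of weight $1$ and with no time variable.

Steps 1–3 bound the amplitude by $(C\mathcal L)^{Cm}\lambda^{g-p}$, where $m\le C(p+g)$.

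We can also run the growth process of Lemma 3 starting from the dummy tree, or from a dummy point on the marked edge. Count only ordinary vertices in the score. Initially $\Phi\ge1$, and neither saturation nor simple moves decrease $\Phi$. So (13) is also at most $(C\mathcal L)^{Cm}\lambda$. The total is at most
$$\sum_{g\ge0}\ \sum_{m\le\min(C(p+g),\,\ell^5)}(C\mathcal L)^{Cm}\,m^{C(g+p)}\,\lambda^{\max(1,\,g-p)}=O(\lambda^{1/2}).\qquad∎$$

## 7. Approximate fields

Represent $\varphi_{W^\lambda}$ by the vacuum of the Araki–Wyss Fock space [AW], in which $\hat a=\sqrt{1-W^\lambda}\,b+\sqrt{W^\lambda}\,c^*$. This space has $M$ modes. Let $\mathsf N$ be its number operator.

For $a<1$ close to $1$, the function
$$\phi(\zeta)=\log(1-a\zeta)/\log(1-a)$$
maps a disc $|\zeta|\le\varrho$, with $\varrho>1$, into $\mathcal U$. It satisfies $\phi(0)=0$ and $\phi(1)=1$.

A *polynomial* now means a noncommutative polynomial in $\gamma$, of degree at most $C_N$, whose tensor coefficients have Hilbert–Schmidt norm at most $\lambda^{-C_N}$. For such a $Z$, let $Z^{[j]}$ be the coefficient of $\zeta^j$ in $Z(\gamma^{\phi(\zeta)}(t))$.

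**Lemma 6.** *For a letter $X^0$ of size $\kappa$ and for $j\le\ell$,*
$$\|(X^0)^{[j]}\,1(\mathsf N\le3\ell^3)\|\le\lambda^{-C}\theta^\kappa\varrho^{-j},$$
*with $C$ independent of $N$.*

*Proof.* Let $\sigma$ be the product state in which each mode is occupied with probability $1/M$. Then $1(\mathsf N\le3\ell^3)\le4M^{3\ell^3}\sigma$. On the fields, $\sigma$ is quasi-free with distribution $W^\lambda+(1-2W^\lambda)/M$. So Proposition 5 applies to it.

Let $\mathbb X$ be any splitting of $(X^0)^{[j]}$, and let $q=\ell^3$. By Jensen's inequality,
$$\|\mathbb X\,1(\mathsf N\le3\ell^3)\|^{2q}\le4M^{3\ell^3}\operatorname{Tr}\big[(\sigma\otimes1)(\mathbb X^*\mathbb X)^q\big].$$
The trace is the coefficient of $\prod_{i\le2q}\zeta_i^j$ in an expectation of type (a), with $z_i=\phi(\zeta_i)$. By Cauchy's estimate it is at most $(\lambda^{-C_1}\theta^\kappa\varrho^{-j})^{2q}+e^{-\lambda^{-2}/2}$. Take $2q$-th roots. ∎

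Define the approximate field, and the approximate value of a polynomial, by
$$\tilde\gamma(t)=\sum_{j\le\ell}\gamma^{[j]}(t),\qquad Z'=Z(\tilde\gamma(t))\,1(\mathsf N\le2\ell^3).$$
Each $\gamma^{[j]}$ changes $\mathsf N$ by at most $2j+1$. The difference $Z(\tilde\gamma)-\sum_{j\le\ell}Z^{[j]}$ consists of products of total order greater than $\ell$. Lemma 6, applied to $\gamma$, therefore gives
$$\Big\|Z'-\sum_{j\le\ell}Z^{[j]}\,1(\mathsf N\le2\ell^3)\Big\|\le e^{-c\ell}.\tag{14}$$
In particular, for some $C_0$ independent of $N$,
$$\|(X^0)'\|\le\lambda^{-C_0}\theta^\kappa.\tag{15}$$

Let $P_j=1(\mathsf N\le j\ell^2)$ for $j<\ell$, let $P_\ell=1$, and put
$$|||Y|||=\max_{0\le j\le\ell}2^{-j}\|YP_j\| .$$
Since $Z'P_j=P_{j+1}Z'P_j$ for $j<\ell$, we have
$$|||Y_1Y_2|||\le\|Y_1\|\,|||Y_2|||,\qquad|||YZ'|||\le2\,|||Y|||\,\|Z'\|.\tag{16}$$

Call $Y$ *negligible* if $|||Y|||\le e^{-c\ell}$ for some fixed $c>0$. The following are negligible.

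- $(Z_1Z_2)'-Z_1'Z_2'$, because it vanishes on the range of $P_{\ell-1}$.
- $Z'$, if $Z$ vanishes by the anticommutation relations. This follows from (14).
- $\frac d{dt}Z'-(\dot Z)'$, where $\dot Z$ is the total derivative along $\dot\gamma=\lambda v_t(\gamma,\gamma,\gamma)$. This follows as (14) did, since the coefficients of $\phi$ are $O(\varrho^{-j})$ and sum to $1$.

## 8. Stability

Unprimed polynomials are now evaluated at the true fields $\gamma(t)$. Put $D(t)=|||\gamma(t)-\gamma'(t)|||$.

**Proposition 7.** *In each window, $D(t)\le\lambda^{-C_N}\big(D(t_0)+e^{-c\ell}\big)$.*

Put $\hbar=\theta^{1/4}$ and
$$\beta_\kappa=\lambda^{C_0+1}\theta^{-\kappa/2+\kappa^2/(8N)}.$$
From now on letters are normalized as $X=\beta_\kappa\hbar^{-|S|}X^0$. Since $|S|\le2\kappa+1$, (15) gives
$$\|X'\|\le1.\tag{17}$$

A *word* is a product of letters in which legs of different factors may be contracted with each other, or with scalar tensors of norm at most $1$. Write $[X^j]$ for a sum of at most $C_N$ words, each with at most $j$ letters. A polynomial is *tiny* if its coefficients are smaller than every power of $\lambda$. Identities below hold up to tiny polynomials.

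Anticommuting two fields produces a contraction, which opens two leaves. Hence
$$X_1X_2=\pm X_2X_1+\hbar^2[X^2].\tag{18}$$
Each correction term is again in reversed order. It consists of $X_2$ and $X_1$ with more leaves opened and contracted with each other.

**Lemma 8 (slow variables).** *For $N$ large enough, each letter $X$ has an associated polynomial $Y(t)$, $t\in I$, of the same parity, such that*
$$Y=X+o(1)[X^1],\qquad\dot Y=\lambda^3[X^5].$$

*Proof.* At each leaf of $X$ that is not open, substitute the tree series expressing $\gamma(t_1)$ in terms of $\gamma(t)$. Keep the terms with at most $N$ vertices in total. This defines $Y$.

Replacing the sharp time orderings by $\Theta$ makes a tiny error. Each term is then a letter whose additional $\mathfrak e$ legs are contracted with vectors of norm $O(\mathcal L^2)$. Since $\beta_\kappa/\beta_{\kappa+1}\le\theta^{1/4}$, the first claim follows.

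The full series is constant along the flow, order by order. So $\dot Y$ consists of the terms with exactly $N$ vertices, with one leaf replaced by $\lambda v_t(\gamma,\gamma,\gamma)$. Each such tree has an edge that divides it into parts of sizes $\kappa_1,\kappa_2\ge N/5$. Cut this edge, and sort the fields into those of the first part, those of the second part, and the three new ones. Contractions produced by the sorting only open more leaves.

The result is a sum of words with five letters. Their coefficients are at most
$$\mathcal L^{C_N}M^2\,\frac{\beta_N}{\beta_{\kappa_1}\beta_{\kappa_2}\beta_0^3}\le\mathcal L^{C_N}M^2\,\lambda^{-4C_0-4}\,\theta^{N/25}.$$
Since $C_0$ does not depend on $N$, we can fix $N$ so that this is at most $\lambda^3$. ∎

Let $A=\sum_YY^*Y$, with all legs contracted, and let $\Lambda=(1+A)^{1/2}$. Lemma 8 gives $\sum X^*X\le2\Lambda^2$.

**Lemma 9.** *For each fixed integer $k$,* $\ c_k:=\max_X\|\Lambda^kX\Lambda^{-k-1}\|\le C$.

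*Proof.* Fix a splitting $X_{oi}$ and vectors $\xi_i$. Reverse the product $X_{oi}^*X_{oi'}$ by (18). This gives boundedly many terms $\sum_aX^1_{oi'a}(X^2_{oia})^*$, where $X^1,X^2$ are letters and the coefficients are at most $1$. Thus
$$\sum_o\Big\|\sum_iX_{oi}\xi_i\Big\|^2\le\sum_{\text{terms}}\ \sum_{o,i,i',a}\|(X^1_{oi'a})^*\xi_i\|\,\|(X^2_{oia})^*\xi_{i'}\|\le C\sum_i\|\Lambda\xi_i\|^2 .$$
So $c_0\le C$. Taking adjoints gives $c_{-1-k}=c_k$.

Since $A$ is even, (18) gives $[A,X]=\hbar^2[X^3]$. For $k\ge1$ it follows that
$$c_k\le c_{k-2}+C\hbar^2c_{k-2}c_{k-1}c_k+1 .$$
All the $c_k$ are finite and $\hbar\to0$. So the term containing $c_k$ can be absorbed, and induction finishes the proof. ∎

*Proof of Proposition 7.* Put $B=(1+A)^3$ and $\Psi=B^{-1}B'$. For a polynomial $Z$ define
$$\delta Z=Z\Psi-\Psi Z'.$$
We have $\|\Psi\|+\|\Lambda\|\le\lambda^{-C_N}$. By Section 7, up to negligible errors, $\delta$ respects the anticommutation relations and satisfies
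$$\delta(Z_1Z_2)=Z_1\,\delta Z_2+(\delta Z_1)\,Z_2'.\tag{19}$$

Put $|Z|_k=|||\Lambda^kZ|||$ and
$$e(t)=|1-\Psi|_0+\max_Y|\delta Y|_0+e^{-c\ell}.$$
We choose $c$ so small that all negligible errors below are $O(\lambda^3e)$. If $Z$ is tiny, (19) bounds $|\delta Z|_k$ by $|\delta\gamma|_0$ times an arbitrarily high power of $\lambda$. Lemma 8 thus gives $\max_X|\delta X|_0\le Ce$, and tiny polynomials also contribute $O(\lambda^3e)$.

By (16), (17), (19) and Lemma 9, up to these errors,
$$\big|\delta[X^j]\big|_k\le C\max_X|\delta X|_{k+j-1}.\tag{20}$$

*Gain of regularity.* By the definition of $\Psi$, we have $\delta B=(1-\Psi)B'$. So $|\delta B|_0\le Ce$. Apply $\delta$ to the identity $BX=XB+\hbar^2[X^7]$. This gives
$$B\,\delta X=X\,\delta B-(\delta B)X'+(\delta X)B'+\hbar^2\,\delta[X^7].$$
Take the norm $|\cdot|_{-1}$ and use (20). Then $\max|\delta X|_5\le Ce+C\hbar^2\max|\delta X|_5$, and hence
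$$\max_X|\delta X|_5\le Ce.\tag{21}$$

*Evolution.* By Lemma 8, $\dot B=\lambda^3[X^{10}]$. Differentiating $B\Psi=B'$ gives
$$\dot\Psi=-B^{-1}\big(\delta\dot B-(1-\Psi)(\dot B)'\big).$$
By (20) with $k=-5$ and (21), $|\dot\Psi|_1\le C\lambda^3e$. Moreover
$$\tfrac d{dt}\,\delta Y=\delta\dot Y+Y\dot\Psi-\dot\Psi\,Y',$$
and each term on the right has $|\cdot|_0$ norm at most $C\lambda^3e$. Since $|I|\le\lambda^{-2}$, Gronwall's inequality gives $e(t)\le2e(t_0)$.

*Comparison with $D$.* For every polynomial,
$$Z-Z'=\delta Z+Z(1-\Psi)-(1-\Psi)Z'.$$
With $Z=\gamma$ this gives $D\le\lambda^{-C_N}e$. Conversely, telescoping products gives $|||Z-Z'|||\le\lambda^{-C_N}(D+e^{-c\ell})$. Since $1-\Psi=B^{-1}(B-B')$, the same identity then gives $e\le\lambda^{-C_N}(D+e^{-c\ell})$. ∎

## 9. Conclusion

*Proof of the Theorem.* The assertion about (BN) was proved in Lemma 1.

Since $\tilde\gamma(0)=\gamma(0)$, we have $D(0)\le2^{-\ell}\sqrt M$. There are $O(\lambda^{-\epsilon})$ windows, and $\ell\ge\lambda^{-2\epsilon}$. Proposition 7 therefore gives
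$$\sup_{t\le T\lambda^{-2}}D(t)\le\exp\big(C\lambda^{-\epsilon}\mathcal L-c\ell\big)\le e^{-c\ell/2}.$$

In a product of $p$ fields applied to the vacuum, replace the fields by their approximations one at a time, from the right. The error is at most $\lambda^{-Cp}e^{-c\ell/2}$.

Let $F$ be the function of Proposition 5(b). Up to $o(1)$, the expectation of the approximate product is the sum of the Taylor coefficients of $F(\phi(\zeta_1),\dots,\phi(\zeta_p))$ with all indices at most $\ell$. By Cauchy's estimate this sum is $F(1,\dots,1)+O(\varrho^{-\ell})$. Proposition 5(b) and Lemma 2 now prove (b).

For (a), take equal times and multiply each $f_i$ by $e^{-it\omega}$. These phases cancel in every Wick pairing. This proves (a) for polynomials in local fields, which are dense in the CAR algebra. ∎

*Proof of the Corollary.* Put
$$\chi_j(q)=\prod_{l=1}^d\Big(1-\prod_{i\ne l}\cos^{2j}q_i\Big),\qquad u_j=u\prod_{i=2}^4\chi_j(k_1+k_i).$$
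Each $u_j$ satisfies our hypotheses, including (N). The functions $|u|^2-|u_j|^2$ are nonnegative, are bounded in the Wiener norm, and tend to zero almost everywhere.

Let $Q_j$ be the collision map for $u_j$. For fixed $s$, the corresponding difference of the functions $J_s(1)$ tends to zero uniformly in $K$. It is dominated by $C\|E1(s)\|_3^3$, which is integrable. So $(Q-Q_j)(1)\to0$ uniformly. By positivity, $Q_j\to Q$ in norm as trilinear maps on continuous functions.

The solutions of (BN) therefore converge, locally uniformly in time. Apply the Theorem to each $u_j$ and diagonalize, using the separability of the CAR algebra. ∎

## References

[AW] H. Araki, W. Wyss, Representations of canonical anticommutation relations, *Helv. Phys. Acta* 37 (1964).

[Ba] A. Barvinok, *Combinatorics and Complexity of Partition Functions*, Springer, 2016.

[BCEP] D. Benedetto, F. Castella, R. Esposito, M. Pulvirenti, *Math. Models Methods Appl. Sci.* 15 (2005), 1811–1843; *Comm. Math. Phys.* 277 (2008), 1–44.

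[CC] E. Cárdenas, T. Chen, Quantum Boltzmann dynamics and bosonized particle-hole interactions in fermion gases, *J. Stat. Phys.* 193 (2026).

[CHo] X. Chen, J. Holmer, The derivation of the Boltzmann equation from quantum many-body dynamics, arXiv:2312.08239.

[CHt] T. Chen, M. Hott, Derivation of renormalized Hartree–Fock–Bogoliubov and quantum Boltzmann equations in an interacting Bose gas, arXiv:2401.06298.

[DH1] Y. Deng, Z. Hani, Full derivation of the wave kinetic equation, *Invent. Math.* 233 (2023).

[DH2] Y. Deng, Z. Hani, Long time justification of wave turbulence theory, arXiv:2311.10082.

[ESY] L. Erdős, M. Salmhofer, H.-T. Yau, On the quantum Boltzmann equation, *J. Stat. Phys.* 116 (2004).

[HL] T. G. Ho, L. J. Landau, Fermi gas on a lattice in the van Hove limit, *J. Stat. Phys.* 87 (1997).

[Hu] N. M. Hugenholtz, Derivation of the Boltzmann equation for a Fermi gas, *J. Stat. Phys.* 32 (1983).

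[KB] L. Kadanoff, G. Baym, *Quantum Statistical Mechanics*, Benjamin, 1962.

[LEC] A. Lempel, S. Even, I. Cederbaum, An algorithm for planarity testing of graphs, in *Theory of Graphs*, Gordon and Breach, 1967.

[LP] J. Lukkarinen, S. Pirnes, Symmetric and antisymmetric cumulant hierarchies and Wick polynomials of operators, arXiv:2610.31374.

[LS1] J. Lukkarinen, H. Spohn, Not to normal order, *J. Stat. Phys.* 134 (2009).

[LS2] J. Lukkarinen, H. Spohn, Weakly nonlinear Schrödinger equation with random initial data, *Invent. Math.* 183 (2011).

[MNST] P. S. Madsen, P. T. Nam, H. Spohn, M.-B. Tran, On the asymptotic behavior at the kinetic time of a weakly interacting Fermi gas, arXiv:2605.13499.

[Ne] E. Nelson, Analytic vectors, *Ann. of Math.* 70 (1959).

[No] L. W. Nordheim, *Proc. Roy. Soc. London A* 119 (1928), 689.

[NSY] B. Nachtergaele, R. Sims, A. Young, Lieb–Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems, *Contemp. Math.* 717 (2018).

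[UU] E. A. Uehling, G. E. Uhlenbeck, *Phys. Rev.* 43 (1933), 552–561.
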